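\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\supp}{\operatorname{supp}}

\title[Unitary VOSAs are Strongly Graded-Local]{Every Unitary Vertex Operator Superalgebra is Strongly Graded-Local}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every simple unitary vertex operator superalgebra is energy-bounded and strongly graded-local. In the purely even case this is the strong locality conjecture of Carpi, Kawahigashi, Longo and Weiner. Using the work of Henriques and Tener on local nets, we also prove that every irreducible graded-local conformal net comes from a unitary vertex operator superalgebra. The two notions are therefore in bijection, as conjectured by Carpi, Gaudio and Hillier.
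\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chiral conformal field theory has an algebraic formulation, by vertex operator algebras (VOAs), and an operator-algebraic one, by conformal nets on $S^1$. When Fermi fields are allowed, these become vertex operator superalgebras (VOSAs) and graded-local conformal nets. In the unitary case the two formulations are expected to describe the same objects.

Carpi, Kawahigashi, Longo and Weiner \cite{CKLW18} associated a conformal net to every simple unitary VOA which is \emph{strongly local}. This means that the vertex operators satisfy polynomial energy bounds, and that smeared vertex operators in disjoint intervals generate commuting von Neumann algebras. Carpi, Gaudio and Hillier \cite{CGH25} extended the construction to \emph{strongly graded-local} VOSAs. They conjectured that every simple unitary VOSA is strongly graded-local, and that every irreducible graded-local conformal net arises in this way \cite[Conjectures 4.33 and 8.10]{CGH25}. The even cases are \cite[Conjectures 8.18 and 9.4]{CKLW18}.

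The first conjecture has been checked for many families of models, see e.g.\ \cite{CKLW18,CTW22,CGH25,Gau25}, and recently for all strongly rational unitary VOAs \cite{OAI26}. The even case of the second conjecture was proved by Henriques and Tener \cite{HT25,HT26a,HT26b}. In \cite{HT26b} they also show that strong locality is equivalent to a number of other regularity conditions, and conjecture that these always hold. For a general unitary VOA, even the energy bounds were not known.

In this paper we prove both conjectures of \cite{CGH25}. \emph{Every simple unitary VOSA is strongly graded-local} (Theorem \ref{theo:locality}), with no assumption of rationality, $C_2$-cofiniteness or finite generation. Moreover, \emph{the map $V\mapsto\A_V$ is a bijection} between isomorphism classes of simple unitary VOSAs and of irreducible graded-local conformal nets (Theorem \ref{theo:back}). The work of Henriques and Tener is used for the surjectivity, but not for Theorem \ref{theo:locality}.

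The main estimate is Theorem \ref{theo:bound}. If $a$ has conformal weight $d$ and $P_E$ is the projection onto energies at most $E$, then $\norm{P_EY(a,1)P_E}=O(E^d)$, and this exponent is sharp. The square of this norm is controlled by an operator product expansion. Inequalities of this kind appear in \cite{CT23,CTW22,OAI26}. Their drawback is that the expansion contains fields of higher weight than $a$, which \cite{OAI26} handles by $C_2$-cofiniteness. We use instead the quantum energy inequality of Fewster and Hollands \cite{FH05}. It forces the product of two fields to be so singular that only fields of weight at most about $\frac23(d+c)$ matter, where $c$ is the central charge. For large $d$ this is less than $d$, so the estimates close on a finite set of fields. The idea that light terms can control a whole correlation function comes from the conformal bootstrap, cf.\ \cite{HKS14}.

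In Section \ref{sec:locality}, diffeomorphism covariance turns the sharp estimate into a local one, and this gives strong graded locality. The passage from global to local energy bounds is due to Carpi, Tanimoto and Weiner \cite{CTW22}, who assume energy bounds of order $d-1$. We show that the pointwise estimate is enough. Bounded local regularizations of fields are used in a related way in \cite{HT26b}. Section \ref{sec:further} collects some consequences, and Section \ref{sec:back} proves the second conjecture.

\section{Preliminaries}

We follow the conventions of \cite{CGH25} and recall the results that we need.

\subsection{Unitary VOSAs and smeared vertex operators}

Let $V$ be a simple unitary VOSA, with vacuum $\Omega$, conformal vector $\nu$, central charge $c\geq0$ and PCT operator $\theta$. Then $V=\bigoplus_{j\in\frac12\Z_{\geq0}}V_j$, with $\dim V_j<\infty$ and $V_0=\mathbb{C}\Omega$. The scalar product $(\cdot|\cdot)$ is linear in the second variable. We write $\Hil$ for the completion of $V$, $\Hil^\infty$ for the Fr\'echet space of smooth vectors for $L_0$, $\Gamma$ for the grading unitary and $Z=(1-i\Gamma)/(1-i)$.

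For $a\in V_d$ we write $Y(a,z)=\sum_{n\in\Z-d}a_nz^{-n-d}$ and $d_a=d$. If $a$ is quasi-primary, the adjoint of $a_n$ on $V$ is $\overline a_{-n}$, where $\overline a=(-1)^{2d^2+d}\theta(a)$. If $a$ is primary, then
\begin{equation}\label{eq:primary}
[L_m,a_n]=((d-1)m-n)a_{m+n}\qquad\forall m\in\Z .
\end{equation}
By unitarity, $V$ is spanned by words in $L_{-1}$ and $L_{-2}$ applied to primary vectors, among which we count $\Omega$.

A vector $a$ satisfies \textbf{$k$-th order energy bounds} if $\norm{a_n\psi}\leq C(1+|n|)^s\norm{(L_0+1)^k\psi}$ for some $C,s$, all $n$ and all $\psi\in V$. If every vector satisfies such bounds, $V$ is \textbf{energy-bounded}. We use the angular variable $x\in(-\pi,\pi]$. Test functions lie in $C^\infty(S^1)$ for even fields and in $e^{ix/2}C^\infty(S^1)$ for odd fields. Put $\widehat f_n=\frac1{2\pi}\int f(x)e^{-inx}dx$ and $\norm f_s=\sum_n(1+|n|)^s|\widehat f_n|$.

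Suppose that $V$ is energy-bounded. The \textbf{smeared vertex operator} $Y(a,f)$ is the closure of $\sum_n\widehat f_na_n$. These operators have $\Hil^\infty$ as a common invariant core and act continuously on it. For quasi-primary $a$ we have $Y(\overline a,\overline f)\subseteq Y(a,f)^*$. For an interval $I$ and $\F\subseteq V$, let $\A_\F(I)$ be the von Neumann algebra generated by the $Y(a,f)$ with $a\in\F$ and $\supp f\subset I$. Then $V$ is \textbf{strongly graded-local} if $\A_V(I')\subseteq Z\A_V(I)'Z^*$ for all $I$, where $I'$ is the complementary interval. In this case $\A_V$ is an irreducible graded-local conformal net, which determines $V$ up to isomorphism \cite[Theorems 4.28 and 4.29]{CGH25}.

We need three more facts about an energy-bounded $V$.
\begin{itemize}
\item[(a)] If $\supp f\subset I$ and $\supp g\subset I'$, then $Y(a,f)$ and $Z^*Y(b,g)Z$ commute on $\Hil^\infty$ \cite[Proposition A.1]{CGH25}.
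\item[(b)] Let $A$ be a bounded operator. Suppose that $(A^*\xi|Y(a,f)\psi)=(Y(a,f)^*\xi|A\psi)$ for all $\xi,\psi\in V$ and all real $f$ supported in $I$. Then $AY(a,f)\subseteq Y(a,f)A$ for all $f$ supported in $I$ \cite[Lemma 4.17]{CGH25}.
\item[(c)] If a set $\F$ of quasi-primary vectors generates $V$ and $\A_\F(I')\subseteq Z\A_\F(I)'Z^*$ for some $I$, then $V$ is strongly graded-local \cite[Theorem 6.4]{CGH25}.
\end{itemize}

\subsection{The diffeomorphisms and the energy-momentum field}

The vector $\nu$ always satisfies linear energy bounds, so $T(g):=Y(\nu,g)$ is defined without assumptions on $V$. It is self-adjoint for real $g$. The Virasoro algebra integrates to a projective unitary representation $U$ of the double cover of $\operatorname{Diff}^+(S^1)$. Each $U(\gamma)$ preserves $\Hil^\infty$ and is bounded for the norms $\norm{(L_0+1)^k\,\cdot\,}$, $k\in\Z_{\geq0}$. For real $g$ and $\psi\in\Hil^\infty$, the map $t\mapsto e^{itT(g)}\psi$ is differentiable in $\Hil^\infty$. See \cite{Tol99} for these facts. On $\Hil^\infty$ we have the transformation law, see \cite{FH05},
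\begin{equation}\label{eq:schwarz}
U(\gamma)T(g)U(\gamma)^*=T\big((\gamma'g)\circ\gamma^{-1}\big)-\frac{c}{24\pi}\int g\Big(S\gamma+\frac{\gamma'^2-1}{2}\Big)dx,
\end{equation}
where $S\gamma=(\gamma''/\gamma')'-\frac12(\gamma''/\gamma')^2$. If $V$ is energy-bounded, $a$ is primary of weight $d$ and $f$ is supported in an interval, then
\begin{equation}\label{eq:cov}
U(\gamma)Y(a,f)U(\gamma)^*=Y(a,f_\gamma),\qquad f_\gamma\circ\gamma=\pm\gamma'^{\,d-1}f .
\end{equation}
The pointwise sign occurs only for odd $a$. For M\"obius transformations it is enough that $a$ be quasi-primary \cite[Proposition 4.24 and Remark 4.25]{CGH25}.

The next lemma is the quantum energy inequality of \cite{FH05}, written on the circle.

\begin{lem}\label{lem:qei}
Let $g\in C^\infty(S^1)$ be strictly positive. Set
\[
\epsilon^{-1}=\frac1{2\pi}\int\frac{dx}{g},\qquad Q(g)=\frac{c}{48\pi}\int\frac{g'^2}{g}\,dx,
\]
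and let $\gamma$ be a diffeomorphism with $\gamma'=\epsilon/g$. Then $U(\gamma)(T(g)+Q(g))U(\gamma)^*=\epsilon L_0+\mu$ for some number $\mu\geq0$. In particular $T(g)\geq-Q(g)$.
\end{lem}

\begin{proof}
Integration by parts gives $\int gS\gamma=\frac12\int g'^2/g$, and $\int g\gamma'^2=2\pi\epsilon$. So \eqref{eq:schwarz} gives the identity with $\mu=\frac c{24}(\widehat g_0-\epsilon)$. The harmonic mean $\epsilon$ of $g$ is at most its arithmetic mean $\widehat g_0$.
\end{proof}

\section{Energy bounds for unitary VOSAs}\label{sec:bounds}

For $E\geq1$, let $P=P_E$ be the projection onto the finite dimensional space $\bigoplus_{j\leq E}V_j$. Define the finite sum
\[
\Phi(a)=\Phi_E(a):=PY(a,1)P=\sum_nPa_nP .
\]
This section is devoted to the following result.

\begin{theo}\label{theo:bound}
Let $V$ be a simple unitary VOSA and let $a\in V_d$. There is a constant $C$ such that
\begin{equation}\label{eq:main}
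\norm{\Phi_E(a)}\leq CE^{d}\qquad\forall E\geq1,
\end{equation}
and $\norm{a_n\psi}\leq C(1+|n|)^d\norm{(L_0+1)^d\psi}$ for all $n$ and all $\psi\in V$. In particular, $V$ is energy-bounded.
\end{theo}

\begin{rem}
The exponent in \eqref{eq:main} is sharp for every non-zero quasi-primary $a$ of weight $d>0$. Indeed, $\norm{\Phi_E(a)\Omega}^2=\norm a^2\sum_{0\leq n\leq E-d}\binom{2d+n-1}{n}$ grows like $E^{2d}$.
\end{rem}

In this section, $C$ denotes positive constants which may depend on $V$ and on the finitely many vectors of $V$ fixed in advance. They never depend on $E$, nor on the parameters $t,t_0,q,w$ below.

\subsection{Virasoro descendants}

\begin{lem}\label{lem:vir}
If $|h_m|\leq1$ for all $m\in\Z$, then $\norm{\sum_mh_mPL_mP}\leq(12+c)E^2$.
\end{lem}

\begin{proof}
Only the terms with $|m|\leq E$ contribute. Let $u$ be the real or the imaginary part of $\sum_{|m|\leq E}h_me^{imx}$. Then $|u|\leq3E$ and $\int u'^2\leq4\pi E^3$. Lemma \ref{lem:qei} with $g=6E\pm u$ gives $\mp PT(u)P\leq6E^2+cE^2/36$.
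\end{proof}

\begin{lem}\label{lem:desc}
For homogeneous $b\in V$ and $j\in\{1,2\}$, we have $\norm{\Phi(L_{-j}b)}\leq CE^j\norm{\Phi(b)}$.
\end{lem}

\begin{proof}
The case $j=1$ follows from $\Phi(L_{-1}b)=[PL_0,\Phi(b)]-d_b\Phi(b)$. For $j=2$, write $Y(L_{-2}b,z)$ as the normally ordered product of $Y(\nu,z)$ and $Y(b,z)$, and move the term with $L_{-1}$ to the left. Since $PL_m=PL_mP$ for $m<0$ and $L_mP=PL_mP$ for $m\geq0$, we get
\[
\Phi(L_{-2}b)=\Big(\sum_{m<0}PL_mP\Big)\Phi(b)+\Phi(b)\Big(\sum_{m\geq0}PL_mP\Big)-\Phi(L_{-1}b).
\]
Now apply Lemma \ref{lem:vir}.
\end{proof}

\subsection{The two-point function at bounded energy}

Fix a non-zero primary vector $a$ of weight $d>0$, and set $N=E+d$. Consider the Laurent series
\[
X(q):=PY(\overline a,1)Y(a,q)P,\qquad F(q):=(1-q)^{2d}X(q).
\]
Their coefficients are operators on $PV$, each given by a finite sum.

\begin{lem}\label{lem:ope}
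$F$ is a Laurent polynomial with exponents in $[-N,N]$. There are vectors $v_k\in V_k$, independent of $E$, such that
\begin{equation}\label{eq:ope}
F(1-w)=\sum_{k\in\Z_{\geq0}}w^k\Phi(v_k)\qquad\text{for }|w|<1 .
\end{equation}
\end{lem}

\begin{proof}
We have $\overline a_{(j)}a=0$ for $j\geq2d$, because $V$ has no negative weights. Hence
\[
(z-q)^{2d}PY(\overline a,z)Y(a,q)P=\pm(z-q)^{2d}PY(a,q)Y(\overline a,z)P .
\]
On the left, $a_nP=0$ for $n>E$, so the exponents of $q$ are at least $-N$. On the right, $Pa_n=0$ for $n<-E$, so they are at most $N$. Thus both sides are a Laurent polynomial in $z$ and $q$. By the Borcherds identity, its Taylor expansion at $z=q$ is $\sum_{k\geq0}(z-q)^kPY(u_k,q)P$, where $u_k=\overline a_{(2d-1-k)}a\in V_k$. Put $z=1$ and $q=1-w$, and expand in $w$. This gives \eqref{eq:ope} with $v_k=\sum_{j=0}^k(-L_{-1})^ju_{k-j}/j!$.
\end{proof}

For $t>0$ define
\[
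Y_t:=\sum_ne^{-tL_0}a_nP,\qquad R(t):=\norm{Y_t}.
\]
By Lemma \ref{lem:ope}, for fixed $E$ the coefficients of $X$ grow polynomially. So the same holds for the norms $\norm{a_nP}$, and $Y_t$ maps $PV$ into $\Hil^\infty$. Moreover $R(t)>0$, since $Y_t\Omega\neq0$. For $q=e^{-2t+i\alpha}$ we have $X(q)q^{L_0+d}=Y_t^*e^{i\alpha L_0}Y_t$. Also $\Phi(a)=e^{tL_0}PY_t$. Therefore
\begin{equation}\label{eq:XR}
\begin{gathered}
R(t)^2\leq\norm{X(e^{-2t})},\qquad \norm{\Phi(a)}\leq e^{tE}R(t),\\
\norm{X(q)}\leq|q|^{-N}R(t)^2\quad\text{for }|q|=e^{-2t}.
\end{gathered}
\end{equation}

The key step is a lower bound on the growth of $R(t)$ as $t\to0$ which is uniform in $E$.

\begin{prop}\label{prop:growth}
For $0<t\leq t_0\leq1/E$, we have $R(t)\geq C^{-1}(t_0/t)^{(2d-c)/3}R(t_0)$.
\end{prop}

\begin{proof}
Fix $t>0$. Choose a unit vector $\psi\in PV$ with $Y_t^*Y_t\psi=R(t)^2\psi$, and put $\xi=Y_t\psi/R(t)$. Then $\xi$ is a unit vector in $\Hil^\infty$, and $Y_t^*\xi=R(t)\psi$. Set
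\[
\ell=\ell(t):=(\xi|L_0\xi)\geq0,\qquad \ell_0:=(\psi|L_0\psi)\in[0,E].
\]

\emph{Step 1.} We compute the energy density of $\xi$. Summing \eqref{eq:primary} over $n$ gives the formal identity $[L_m-L_0,Y(a,1)]=dm\,Y(a,1)$. For $m\geq0$ the operator $L_m$ preserves $PV$. Since $e^{-tL_0}L_m=e^{tm}L_me^{-tL_0}$, we obtain
\[
(e^{tm}L_m-L_0-dm)Y_t\psi=Y_t(L_m-L_0)\psi\qquad\forall m\geq0 .
\]
Take the scalar product with $\xi$ and use $Y_t^*\xi=R(t)\psi$. Complex conjugation then covers negative $m$, and we get
\begin{equation}\label{eq:ward}
(\xi|L_m\xi)=e^{-t|m|}\big(\ell-\ell_0+d|m|+(\psi|L_m\psi)\big)\qquad\forall m\in\Z .
\end{equation}

\emph{Step 2.} We bound $\ell$ from below when $t\leq1/E$. Put $y=\sin(x/2)$ and $r=\sinh t$, and consider
\[
g(x):=\frac{y^2}{y^2+r^2}=1-\tanh t\sum_{m\in\Z}e^{-2t|m|}e^{imx}.
\]
For every $\eta>0$,
\[
\int\frac{g'^2}{g+\eta}\,dx\leq\int\frac{r^4\cos^2(x/2)}{(y^2+r^2)^3}\,dx\leq2\int_\R\frac{r^4\,dy}{(y^2+r^2)^3}=\frac{3\pi}{4r}\leq\frac{3\pi}{4t}.
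\]
Applying Lemma \ref{lem:qei} to $g+\eta$ and letting $\eta\to0$, we find $(\xi|T(g)\xi)\geq-c/(64t)$. By \eqref{eq:ward}, this reads
\[
(1-\lambda)\ell\geq\frac{d\tanh t}{2\sinh^2(3t/2)}-\frac c{64t}-\lambda\ell_0+\tanh t\sum_me^{-3t|m|}(\psi|L_m\psi),
\]
where $\lambda=\tanh t\,\coth(3t/2)$. Since $\tanh$ is increasing and concave on $[0,\infty)$, we have $\frac23\leq\lambda\leq1$. So the left-hand side is at most $\ell/3$. The first term on the right is at least $\frac{2d}{9t}-C$, because $t\leq1$. By Lemma \ref{lem:vir}, the last term has modulus at most $(12+c)tE^2\leq(12+c)E$. Hence
\begin{equation}\label{eq:ell}
\ell(t)\geq\frac{2d-c}{3t}-CE\qquad\text{for }0<t\leq1/E .
\end{equation}

\emph{Step 3.} Apply Jensen's inequality to the spectral measure of $L_0$ in the state $\xi$. For all $t'>0$ it gives
\[
R(t')\geq\norm{Y_{t'}\psi}\geq R(t)e^{-(t'-t)\ell(t)}.
\]
Thus $\log R$ has a supporting line of slope $-\ell(t)$ at every $t$. It is therefore convex, and $(\log R)'=-\ell$ almost everywhere. Integrating \eqref{eq:ell} from $t$ to $t_0$ and using $Et_0\leq1$ completes the proof.
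\end{proof}

\subsection{Proof of the energy bounds}

\begin{proof}[Proof of Theorem \ref{theo:bound}]
Fix an integer $K\geq2c$. Let $\mathcal P$ be a homogeneous basis, containing $\Omega$, of the span of the primary vectors of weight at most $K$. Set
\[
M=M(E):=\max_{a\in\mathcal P}E^{-d_a}\norm{\Phi(a)}.
\]
This number is finite and at least $1$. By Lemma \ref{lem:desc},
\begin{equation}\label{eq:light}
\norm{\Phi(v)}\leq CE^kM\qquad\text{for each fixed }v\in V_k,\ k\leq K .
\end{equation}
We prove that $M^2\leq CM$. Let $a\in\mathcal P$ have weight $d>0$. Put $\tau=1/(2E)$, define $t_0$ by $e^{-2t_0}=1-\tau$, and set
\[
\rho:=\tau^{2d}R(t_0)^2 .
\]
Note that $\tau/2\leq t_0\leq\tau$, and that $(1\pm\tau)^{\pm N}\leq C$.

\emph{Step 1.} We claim that
\begin{equation}\label{eq:upper}
\norm{F(q)}\leq C\rho\qquad\text{for }|1-q|\leq\tau .
\end{equation}
Let $q_1=1-2\tau\geq0$. By Lemma \ref{lem:ope}, the function $G(q)=q^{-\lfloor N\rfloor}(q-q_1)^{-2d}F(q)$ is holomorphic for $|q|\geq1-\tau$, including at infinity. On the circle $|q|=1-\tau$ we have $|q-q_1|\geq\tau$, and hence $|1-q|\leq3|q-q_1|$. So $\norm{G(q)}\leq CR(t_0)^2$ on this circle, by \eqref{eq:XR}. By the maximum principle the same bound holds for all $|q|\geq1-\tau$. If $|1-q|\leq\tau$, then $1-\tau\leq|q|\leq1+\tau$ and $|q-q_1|\leq3\tau$. This proves \eqref{eq:upper}.

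\emph{Step 2.} Let $0<w\leq\tau/2$. We truncate \eqref{eq:ope} after the term $k=K$. The terms kept are bounded by \eqref{eq:light}, and the remainder by \eqref{eq:upper} and Cauchy's estimates. Thus
\begin{equation}\label{eq:up}
\norm{F(1-w)}\leq CM+C(w/\tau)^{K+1}\rho .
\end{equation}
Now define $t$ by $e^{-2t}=1-w$, so that $w/2\leq t\leq w$ and $t\leq t_0$. By \eqref{eq:XR} and Proposition \ref{prop:growth},
\begin{equation}\label{eq:down}
\norm{F(1-w)}\geq w^{2d}R(t)^2\geq C^{-1}(w/\tau)^{2(d+c)/3}\rho\geq C^{-1}(w/\tau)^K\rho .
\end{equation}
The last inequality holds because $d\leq K$ and $c\leq K/2$.

\emph{Step 3.} Take $w=\delta\tau$, with $\delta>0$ small and independent of $E$. Then the last term of \eqref{eq:up} is at most half of the right-hand side of \eqref{eq:down}. Hence $\rho\leq CM$, and \eqref{eq:XR} gives
\[
E^{-2d}\norm{\Phi(a)}^2\leq e\,2^{2d}\rho\leq CM .
\]
For $a=\Omega$ the left-hand side is $1\leq M$. Taking the maximum over $\mathcal P$, we get $M^2\leq CM$, that is, $M\leq C$. Since $K$ can be arbitrarily large, \eqref{eq:light} proves \eqref{eq:main} for every homogeneous vector.

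Finally, $P_Ea_nP_E$ is a Fourier coefficient of $x\mapsto e^{ixL_0}\Phi_E(a)e^{-ixL_0}$, so its norm is at most $CE^d$. Taking $E=(1+j)(1+|n|)$ gives the stated bound for $a_n$ on $V_j$. It extends to $V$ because $a_n$ maps distinct $V_j$ into orthogonal subspaces.
\end{proof}

\section{From unitary VOSAs to graded-local conformal nets}\label{sec:locality}

By Theorem \ref{theo:bound}, all smeared vertex operators are defined. We first bound them in terms of the energy in an interval. Here it is essential that the exponent in \eqref{eq:main} is exactly $d$.

\begin{prop}\label{prop:local}
Let $a$ be primary of weight $d$, and let $k>d$ be an integer. Let $f$ be a test function supported in an interval, and let $h\in C^\infty(S^1,\R)$ satisfy $|h|\leq1$ and $h=1$ on $\supp f$. Put $H=T(h^2)+1+\frac c{12\pi}\int h'^2$. Then there is a constant $C$ such that
\[
|(\xi|Y(a,f)\psi)|\leq C\norm{H^k\xi}\norm{H^k\psi}\qquad\forall\xi,\psi\in\Hil^\infty .
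\]
\end{prop}

\begin{proof}
For any test function $f_1$, we have
\[
P_EY(a,f_1)P_E=\frac1{2\pi}\int f_1(x)e^{ixL_0}\Phi_E(a)e^{-ixL_0}dx .
\]
By \eqref{eq:main}, the norm of this operator is at most $CE^d\int|f_1|$. Let $0<\epsilon\leq2$. For $j\geq0$, let $\Pi_j$ be the spectral projection of $1+\epsilon L_0$ for $[2^j,2^{j+1})$. Then
\[
\norm{\Pi_iY(a,f_1)\Pi_j}\leq C\epsilon^{-d}2^{(i+j)d}\int|f_1|,\qquad\norm{\Pi_j\psi}\leq2^{-jk}\norm{(1+\epsilon L_0)^k\psi}.
\]
Since $k>d$, we can sum over $i$ and $j$. With $C$ independent of $\epsilon$ and $f_1$, we obtain
\begin{equation}\label{eq:form}
|(\xi|Y(a,f_1)\psi)|\leq C\epsilon^{-d}\Big(\int|f_1|\Big)\norm{(1+\epsilon L_0)^k\xi}\norm{(1+\epsilon L_0)^k\psi}.
\end{equation}

Let $0<\eta\leq1$, and take $\epsilon$ and $\gamma$ as in Lemma \ref{lem:qei} for $g=h^2+\eta$. Then $\epsilon\leq2$ and $Q(g)\leq\frac c{12\pi}\int h'^2$. So $U(\gamma)(H+\eta L_0)U(\gamma)^*=\epsilon L_0+\mu'$ with $\mu'\geq1$, and therefore
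\[
\norm{(1+\epsilon L_0)^kU(\gamma)\psi}\leq\norm{(H+\eta L_0)^k\psi}.
\]
Moreover, $g\geq1$ on $\supp f$. So the function $f_\gamma$ in \eqref{eq:cov} satisfies $\int|f_\gamma|=\int\gamma'^{\,d}|f|\leq\epsilon^d\int|f|$. Apply \eqref{eq:form} to $f_\gamma$, $U(\gamma)\xi$ and $U(\gamma)\psi$. The powers of $\epsilon$ cancel, and
\[
|(\xi|Y(a,f)\psi)|\leq C\Big(\int|f|\Big)\norm{(H+\eta L_0)^k\xi}\norm{(H+\eta L_0)^k\psi}.
\]
The vectors on the right are polynomials in $\eta$, so we can let $\eta\to0$.
\end{proof}

\begin{theo}\label{theo:locality}
Every simple unitary VOSA $V$ is strongly graded-local. Hence $\A_V$ is an irreducible graded-local conformal net.
\end{theo}

\begin{proof}
Let $\F$ consist of $\nu$ and all the primary vectors. It generates $V$. Fix an interval $I$. Let $\mathcal S$ be the set of operators $Z^*Y(b,g)Z$ with $b\in\F$ and $\supp g\subset I'$. They generate the von Neumann algebra $\N=Z^*\A_\F(I')Z$. By (c), it suffices to show that $\N\subseteq\A_\F(I)'$.

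Call a bounded operator $B$ \emph{admissible} if $B$ and $B^*$ preserve $\Hil^\infty$ and commute there with every $S\in\mathcal S$. Since $\Hil^\infty$ is a core for every such $S$, admissible operators belong to $\N'$.

\emph{Step 1.} If $u$ is real and supported in $I$, then $e^{itT(u)}$ is admissible. Indeed, let $S\in\mathcal S$ and $\xi,\psi\in\Hil^\infty$. By (a), the function $t\mapsto(e^{itT(u)}\xi|Se^{itT(u)}\psi)$ has zero derivative.

\emph{Step 2.} Let $a\in\F$, and let $f$ be real and supported in $I$. We find admissible operators $B_n$ such that
\begin{equation}\label{eq:approx}
B_n\psi\to Y(a,f)\psi,\qquad B_n^*\psi\to Y(a,f)^*\psi\qquad\forall\psi\in\Hil^\infty .
\end{equation}
For $a=\nu$, take $B_n=-in(e^{iT(f)/n}-1)$. For primary $a$, choose $h$ as in Proposition \ref{prop:local} and supported in $I$. Let $\omega\in C_c^\infty(\R)$ be real and even, with integral $1$, and set
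\[
G_n:=\int\omega(t)e^{itT(h^2)/n}dt .
\]
Applied to a vector of $\Hil^\infty$, this integral converges in $\Hil^\infty$. Hence $G_n$ is self-adjoint and admissible, and $G_n\psi\to\psi$ in $\Hil^\infty$ for all $\psi\in\Hil^\infty$. Also $\norm{G_n}\leq\int|\omega|$.

The operator $G_n$ is a Schwartz function of $T(h^2)$, so $H^kG_n$ is bounded. By Proposition \ref{prop:local}, $G_nY(a,f)G_n$ extends from $\Hil^\infty$ to a bounded operator $B_n$. On $\Hil^\infty$ its adjoint is $G_nY(\overline a,f)G_n$. So $B_n$ is admissible by (a), and \eqref{eq:approx} holds.

\emph{Step 3.} Let $A\in\N$. It commutes with every $B_n$. Hence, for $\xi,\psi\in V$,
\[
(A^*\xi|Y(a,f)\psi)=\lim_n(A^*\xi|B_n\psi)=\lim_n(B_n^*\xi|A\psi)=(Y(a,f)^*\xi|A\psi).
\]
By (b), $AY(a,f)\subseteq Y(a,f)A$ for all $a\in\F$ and all $f$ supported in $I$. The same holds for $A^*$, so $A\in\A_\F(I)'$.
\end{proof}

\section{Further results on energy bounds and examples}\label{sec:further}

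Theorem \ref{theo:bound} also determines the order of the energy bounds, apart from the endpoint. A non-zero Hermitian primary field of integer weight $d>1$ admits no order below $d-1$ \cite[Proposition 3.2]{CTW22}.

\begin{prop}\label{prop:order}
In a simple unitary VOSA, every quasi-primary vector of weight $d\geq\frac32$ satisfies $k$-th order energy bounds for all $k>d-1$.
\end{prop}

The order $k=d-1$ is attained for strongly rational VOAs \cite{OAI26}. We do not prove it in general, and it is not needed here. The proof below uses the commutator argument of \cite[Proposition 3.3]{CTW22} and, as in \cite{OAI26}, M\"obius covariance.

\begin{proof}
Let $\beta_0$ be the infimum of the $\beta\geq0$ such that $\norm{u_0P_E}=O(E^{d_u-1+\beta})$ for all quasi-primary $u$ of integer weight at least $2$. By Theorem \ref{theo:bound}, $\beta_0\leq1$. Fix $\beta>\beta_0$. Every vector is a sum of vectors $L_{-1}^ju$ with $u$ quasi-primary, and $(L_{-1}v)_0=-d_vv_0$. Treating the weights $0$ and $1$ by Theorem \ref{theo:bound}, we get $\norm{v_0P_E}=O(E^{m-1+\beta})$ for every integer $m\geq2$ and every even $v$ of weight at most $m$.

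Let $a$ be quasi-primary of weight $d\geq\frac32$. We may assume that $a=\overline a$. For $n>0$, the graded commutator is
\[
[a_n,a_{-n}]=\sum_{j=0}^{2d-1}\binom{n+d-1}{j}(a_{(j)}a)_0 .
\]
If $a$ is odd, this is $a_na_{-n}+a_{-n}a_n$, a sum of positive operators. Taking $m=2d-1$ gives
\begin{equation}\label{eq:modes}
\norm{a_{\pm n}P_E}^2\leq C(1+n)^{2d-1}E^{2d-2+\beta}.
\end{equation}
If $a$ is even, then $a_{(0)}a\in L_{-1}V_{2d-2}$ by skew-symmetry, so we can take $m=2d-2$. With $P_E=0$ for $E<0$, we have $\norm{a_nP_E}=\norm{a_{-n}P_{E-n}}$, and hence
\[
\norm{a_{-n}P_E}^2\leq\norm{a_{-n}P_{E-n}}^2+\norm{[a_n,a_{-n}]P_E}.
\]
At most $E+1$ iterations give \eqref{eq:modes} again. Thus the non-zero modes satisfy energy bounds of order $k=d-1+\beta/2$.

It remains to treat $a_0$ for even $a$. Let $\gamma$ be a non-trivial dilation fixing $\pm1\in S^1$. By \eqref{eq:cov} and a partition of unity, $U(\gamma)a_1U(\gamma)^*=Y(a,f)$ on $\Hil^\infty$, where $\widehat f_0=\frac1{2\pi}\int\gamma'^{\,d}e^{ix}dx$. This is non-zero because $\gamma'$ is a strictly monotone function of $\cos x$. By interpolation, $U(\gamma)^*$ is bounded for the norm $\norm{(L_0+1)^k\,\cdot\,}$. So $Y(a,f)$ is bounded relative to $(L_0+1)^k$, and so is its average over rotations, which is $\widehat f_0a_0$. This shows that $\beta_0\leq\beta/2$ for all $\beta>\beta_0$. Hence $\beta_0=0$, and the claim follows.
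\end{proof}

Theorem \ref{theo:locality} makes several results in the literature unconditional.

\begin{cor}
Let $V$ be a simple unitary VOSA.
\begin{itemize}
\item[(i)] The covariant subnets of $\A_V$ are in bijection with the unitary subalgebras of $V$, and $\operatorname{Aut}(\A_V)$ is the group of unitary automorphisms of $V$.
\item[(ii)] If $V$ is purely even, it satisfies all the equivalent conditions of \cite[Theorem 5.11]{HT26b}. In particular, it is integrable and has bounded localized vertex operators.
\item[(iii)] The series $\sum_j(\dim V_j)q^j$ converges for $0<q<1$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) follows from \cite[Theorems 6.1 and 4.32]{CGH25}. For (ii), strong locality is one of those conditions. For (iii), take the graded tensor product of $V$ with the real free fermion VOSA. Its even part is a simple unitary VOA, and so it generates a conformal net. By \cite[Theorem B]{HT26a}, $q^{L_0}$ is of trace class in every conformal net. This VOA contains a copy of the even part of $V$, and a copy of the odd part with weights shifted by $\frac12$.
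\end{proof}

As an example, the $969$ holomorphic VOSAs of central charge $24$ shown to be unitary in \cite{Gau25} are all strongly graded-local. This was proved there for $910$ of them.

\section{Back from graded-local conformal nets}\label{sec:back}

We recall the two results on which the converse rests.

The first is due to Henriques and Tener. Let $\B$ be an irreducible local conformal net. Then its $L_0$-eigenspaces are finite dimensional \cite[Theorem B]{HT26a}. Its finite energy vectors form a simple strongly local unitary VOA $W$, with the same Virasoro operators, and $\B=\A_W$, see \cite[Theorem A]{HT25} and \cite[Theorem 5.10]{HT26b}.

The second is a criterion from \cite{CGH25}. Let $\A$ be an irreducible graded-local conformal net on $\Hil=\Hil_0\oplus\Hil_1$, where the index denotes the parity. For a quasi-primary $a\in\Hil$ of weight $d$ and a test function $f$ supported in $I$, put
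\[
a(f):=\sum_{n\geq0}\widehat f_{-n-d}\,\frac{L_{-1}^na}{n!}.
\]
The \textbf{Fredenhagen-J\"or{\ss} operator} $Y_I(a,f)$ is the closure of $A\Omega\mapsto Aa(f)$, $A\in\A(I)'$. There is a quasi-primary vector $\overline a$ of weight $d$, independent of $I$ and $f$, such that $Y_I(\overline a,\overline f)\subseteq Y_I(a,f)^*$ \cite[Proposition 8.6]{CGH25}. Suppose that the $L_0$-eigenspaces are finite dimensional. Suppose also that for every quasi-primary $a$ there are $C,s,k$ such that
\begin{equation}\label{eq:FJ}
\norm{Aa(f)}\leq C\norm f_s\norm{(L_0+1)^kA\Omega}
\end{equation}
for all $I$, all $f$ supported in $I$ and all $A\in\A(I)'$ with $A\Omega\in\Hil^\infty$. Then $\A=\A_V$ for a simple unitary VOSA $V$ \cite[Proposition 8.7 and Theorem 8.9]{CGH25}.

We connect the two results by adding a free fermion. This is a standard device, cf.\ \cite{Hoe95}.

\begin{theo}\label{theo:back}
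Every irreducible graded-local conformal net is of the form $\A_V$ for a simple unitary VOSA $V$. Consequently, $V\mapsto\A_V$ is a bijection between the isomorphism classes of simple unitary VOSAs and those of irreducible graded-local conformal nets.
\end{theo}

\begin{proof}
The map is defined on all simple unitary VOSAs by Theorem \ref{theo:locality}, and it is injective by \cite[Theorem 4.29]{CGH25}. So it suffices to check the criterion above for a given net $\A$.

\emph{Step 1.} Let $\mathcal F$ be the real free fermion net, acting on $\mathcal K=\mathcal K_0\oplus\mathcal K_1$, and let $\varphi\in\mathcal K_1$ be a unit vector of weight $\frac12$. The Bose subnet $\B$ of $\A\hat\otimes\mathcal F$ is an irreducible local conformal net on $(\Hil_0\otimes\mathcal K_0)\oplus(\Hil_1\otimes\mathcal K_1)$. Hence $\B=\A_W$ with $W$ as above. Define isometries $\iota_p$ on $\Hil_p$ by $\iota_0\psi=\psi\otimes\Omega$ and $\iota_1\psi=\psi\otimes\varphi$. They raise the energy by $p/2$. So the $L_0$-eigenspaces in $\Hil$ are finite dimensional.

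Let $A\in\A(I)'$ and $B\in\mathcal F(I')$ have the same parity. By twisted Haag duality, the even part of $\A(I)'$ is that of $\A(I')$, and its odd part is that of $\A(I')$ multiplied by $\Gamma$. Hence $A\otimes B\in\B(I')$, by the definition of the graded tensor product \cite[Example 2.7]{CGH25}. If $u\in W$ is quasi-primary and $\supp g\subset I$, then $Y(u,g)$ is affiliated with $\B(I)$ and $Y(u,g)\Omega=u(g)$. Therefore
\begin{equation}\label{eq:tensor}
Y(u,g)(A\Omega\otimes B\Omega)=(A\otimes B)u(g).
\end{equation}
It suffices to prove \eqref{eq:FJ} when $A$ has a definite parity $p$.

\emph{Step 2.} Let $a$ be even, and put $u=a\otimes\Omega$. By \eqref{eq:tensor},
\[
(Y(u,f)^*w|A\Omega\otimes\zeta)=(w|Aa(f)\otimes\zeta)\qquad\forall w\in W
\]
whenever $\zeta=B\Omega$ with $B\in\mathcal F(I')$ of parity $p$. By the Reeh-Schlieder theorem, this extends to all $\zeta\in\mathcal K_p$. Take $\zeta=\Omega$ if $p=0$ and $\zeta=\varphi$ if $p=1$. Since $\iota_pA\Omega$ is smooth, we get $\iota_pAa(f)=Y(u,f)\iota_pA\Omega$. So \eqref{eq:FJ} follows from the energy bounds for $u$.

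\emph{Step 3.} Let $a$ be odd. Then $u=a\otimes\varphi$ is quasi-primary. The function $g=e^{-ix/2}f$ belongs to $C^\infty(S^1)$, and $\widehat g_{n-1/2}=\widehat f_n$. It follows that $\iota_1^*u(g)=a(f)$ and $\norm g_s\leq2^s\norm f_s$. For every even $A\in\A(I)'$, equation \eqref{eq:tensor} with $B=1$ gives
\begin{equation}\label{eq:odd}
Aa(f)=\iota_1^*Y(u,g)\iota_0A\Omega .
\end{equation}
This proves \eqref{eq:FJ} for even $A$.

Now let $A$ be odd, with $A\Omega\in\Hil^\infty$. Put $u'=\overline a\otimes\varphi$ and $g_1=e^{-ix/2}\overline f$. For every even $A_0\in\A(I)'$, we apply \eqref{eq:odd} to $\overline a$ and $\overline f$ and find
\[
(A_0\Omega|Aa(f))=(A_0\overline a(\overline f)|A\Omega)=(A_0\Omega|\iota_0^*Y(u',g_1)^*\iota_1A\Omega).
\]
The first equality uses $Y_I(\overline a,\overline f)\subseteq Y_I(a,f)^*$. The vectors $A_0\Omega$ are dense in $\Hil_0$, which contains $Aa(f)$. Hence $Aa(f)=\iota_0^*Y(u',g_1)^*\iota_1A\Omega$. On smooth vectors, $Y(u',g_1)^*$ is a smeared vertex operator of $W$, so \eqref{eq:FJ} follows again. In all cases the constants depend only on $a$, which completes the proof.
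\end{proof}

\end{document}
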